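\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,a4wide,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\setlist[enumerate,1]{label={\normalfont(\roman*)}}

\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\E{\mathbb{E}}
\def\e{\epsilon}
\def\calE{\mathcal{E}}
\def\Stab{\mathrm{Stab}}

\begin{document}

\title[On the removal of induced bipartite patterns]{On the removal of induced bipartite patterns\\ in groups of prime order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Alon, Fox and Zhao proved a removal lemma, with polynomial bounds, for bi-induced copies of a bipartite graph $F$ in subsets of abelian groups of bounded exponent. Their proof depends on subgroups, and it leaves open whether there is such a lemma in $\Z/p\Z$, with any bounds at all.

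We prove the removal lemma in $\Z/p\Z$ for every $F$ and every prime $p$ outside one exceptional set, which has at most $(\log X)^3$ elements up to $X$. We then show that, for one fixed $F$, no computable function can serve as the bound in this lemma. The same holds in every family of finite abelian groups of unbounded exponent. Thus a family of finite abelian groups either admits polynomial bounds or admits no computable bounds.

The proof of the removal lemma resembles in outline a strategy of Terry and Wolf: we start from a crude factor, use a stabilizer argument to obtain a configuration space of logarithmic dimension, and pull back.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An arithmetic removal lemma says that a subset of a group containing few copies of a pattern is close to one containing none. The first such lemma is due to Green \cite{Green}. Much less is known about \emph{induced} patterns, which prescribe non-membership as well as membership. For graphs, the induced removal lemma \cite{AFKS} holds with tower-type bounds \cite{CF}, and with polynomial bounds for bipartite patterns \cite{AFN}. In vector spaces over a fixed finite field, induced removal was proved for patterns of complexity $1$ by Fox, Tidor and Zhao \cite{FTZ}, again with tower-type bounds, and for general patterns over $\mathbb{F}_p$ by Tidor and Zhao \cite{TZ}. The extension to other groups is posed as an open problem in \cite{FTZ}. We consider the patterns that arise in the study of VC-dimension.

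\begin{definition}[Bi-induced copies]
Let $F$ be a bipartite graph with a left side and a right side, and let $A$ be a subset of an abelian group $G$. An assignment of elements $x_u\in G$ to the left vertices and $y_v\in G$ to the right vertices \emph{bi-induces $F$ in $A$} if $x_u-y_v\in A$ precisely when $uv$ is an edge. We call $A$ \emph{$F$-free} if no such assignment is injective on each side.

For finite $G$, let $t(F,A)$ be the probability that a uniformly random assignment bi-induces $F$ in $A$. We say that $A$ is \emph{$\e$-far from $F$-free} if no $F$-free set $A'$ satisfies $|A\Delta A'|\le\e|G|$.
\end{definition}

Replacing $y_v$ by $-y_v$ gives the equivalent definition in terms of sums used in \cite{AFZ}, where the following is proved.

\begin{theorem}[Removal in bounded exponent \cite{AFZ}]\label{thm:afz}
For every bipartite graph $F$ and integer $r$ there is $C$ such that the following holds. If $G$ is a finite abelian group of exponent at most $r$, $0<\e<1/2$, and $A\subseteq G$ is $\e$-far from $F$-free, then $t(F,A)\ge\e^C$.
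\end{theorem}

Alon, Fox and Zhao conjectured that Theorem \ref{thm:afz} extends to all finite groups \cite[Conjecture 5.2]{AFZ}, and remarked that this seemed to be open even for abelian groups. Their proof models $A$ on a random coset of a small subgroup, a device which is unavailable in $\Z/p\Z$. Our first result is that the removal lemma nevertheless holds there, for all but very few primes.

\begin{theorem}[Removal in groups of prime order]\label{thm:main}
There is a set $\calE$ of primes, with $|\calE\cap[1,X]|\le(\log X)^3$ for all $X\ge1$, such that the following holds. For every bipartite graph $F$ and every $\e>0$ there is $\delta>0$ such that, if $p\notin\calE$ is prime and $A\subseteq\Z/p\Z$ is $\e$-far from $F$-free, then $t(F,A)\ge\delta$.
\end{theorem}

We do not know whether $\calE$ can be taken to be empty. Our proof gives no bound on $\delta$, and our second result shows that no proof can give a computable one.

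\begin{theorem}[No computable bounds]\label{thm:lower}
There is a bipartite graph $F$ with the following property. For every computable function $\delta:\mathbb{N}\to\mathbb{Q}_{>0}$ there is an integer $K\geq 1$ such that every finite abelian group of sufficiently large exponent has a subset $A$ which is $(1/K)$-far from $F$-free and satisfies $t(F,A)<\delta(K)$.
\end{theorem}

In particular, the polynomial bound conjectured in \cite{AFZ} fails in $\Z/p\Z$, as does every bound of tower or Ackermann type. Together with Theorem \ref{thm:afz}, this determines the abelian groups in which the conjecture holds.

\begin{corollary}[A dichotomy]\label{cor:dich}
For a family $\mathcal{G}$ of finite abelian groups, the following are equivalent.
\begin{enumerate}
\item The groups in $\mathcal{G}$ have bounded exponent.
\item For every $F$, the removal lemma holds in $\mathcal{G}$ with $\delta$ polynomial in $\e$.
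\item For every $F$, the removal lemma holds in $\mathcal{G}$ with $\delta$ a computable function of $\lceil1/\e\rceil$.
\end{enumerate}
\end{corollary}

Arbitrarily poor bounds were known for graph properties defined by infinitely many forbidden subgraphs \cite{AS}. Theorem \ref{thm:lower} concerns a single pattern. Polynomial bounds have also recently been shown to fail for ordered binary matrices \cite{OAI}.

The proof of Theorem \ref{thm:main} resembles in outline an argument of Terry and Wolf \cite{TW} on sets of bounded $\mathrm{VC}_2$-dimension. They take a factor supplied by a regularity lemma with poor bounds, apply an approximate version of the stabilizer argument of \cite{AFZ} in its configuration space, and pull back a factor of logarithmic quadratic complexity. Our crude factor comes from a compactness argument, and its configuration space is a torus. We choose a second set $B\subseteq\Z/q\Z$, with $q$ far larger than $p$, which has the same image in this torus as $A$ but has vastly fewer copies of $F$. The stabilizer argument describes $B$ to accuracy $p^{-3}$ using only $O(\log p)$ further coordinates. We can then pull $B$ back to an $F$-free subset of $\Z/p\Z$, unless $p$ divides a certain determinant. The logarithmic dimension is what keeps this determinant small, and hence the exceptional primes rare. The idea of comparing different primes through a torus goes back to Croot \cite{Croot} and Candela and Sisask \cite{CS}, and the final sampling step is adapted from \cite[Section 4]{AFZ}.

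For Theorem \ref{thm:lower} we show that finitely many forbidden patterns can force a tuple of subsets of $\Z$ to record the computation of a counter machine, with the $3$-adic valuation as time and the $5$-adic valuation as space. A halting computation then contains a defect which is very rare, but which can be removed only by changing the input. This is in the spirit of Robinson's tilings \cite{Rob} and of the universality of finitely forcible graphons \cite{CKM}. The sets involved are relatives of an example of Green and Sanders \cite{GS}. To pass from many patterns to one graph, we pull back a $3$-coloring of a configuration space, of the kind used in \cite{TW}.

\textbf{Outline of the paper.} Section \ref{sec:stab} contains the stabilizer argument and the construction of the initial factor, and Theorem \ref{thm:main} is proved in Section \ref{sec:pull}. The rest of the paper is independent of these two sections. Section \ref{sec:halt} encodes a counter machine by forbidden patterns, Section \ref{sec:single} merges these patterns into one graph, and Section \ref{sec:lower} deduces Theorem \ref{thm:lower} and Corollary \ref{cor:dich}.

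\textbf{Notation.} We write $h$ for the number of vertices of $F$, and $\T=\mathbb{R}/\Z$. For $y\in\T^d$, $\|y\|$ is the $\ell^\infty$-distance from $y$ to $0$. The $p$-adic valuation is $v_p$, with $v_p(0)=\infty$. For a statement $S$, $[S]$ is $1$ if $S$ holds and $0$ otherwise.

\section{A robust version of the Alon--Fox--Zhao argument}\label{sec:stab}

For $A\subseteq G$, let $\Stab_\mu(A)=\{x\in G:|A\Delta(A+x)|\le\mu|G|\}$. The first lemma is essentially contained in \cite[Sections 3 and 4]{AFZ}.

\begin{lemma}[Large stabilizers]\label{lem:stab}
There is $C=C(F)$ such that, for $0<\mu<1/2$, every subset $A$ of a finite abelian group $G$ with $t(F,A)<\mu^C$ satisfies $|\Stab_\mu(A)|\ge\mu^C|G|$.
\end{lemma}

\begin{proof}
Let $m=\lceil C_0\mu^{-2}\rceil$ and $s=(m+1)^h$, where $C_0=C_0(h)$ is large enough that $s^2(1-\mu)^m\le1/4$. Suppose that $|\Stab_\mu(A)|<|G|/4s^2$. Choose $x_1,\dots,x_s,y_1,\dots,y_m\in G$ independently and uniformly. With probability at least $1/2$, no $x_i-x_{i'}$ with $i\ne i'$ lies in $\Stab_\mu(A)$ and the $s$ sets $\{j:x_i-y_j\in A\}$ are distinct. By the Sauer--Shelah lemma, these sets then shatter a set of $h$ indices. Use one of these indices for each right vertex of $F$, and the others to tell the left vertices apart. This shows that $F$ is bi-induced by a choice of distinct indices $i$ and distinct indices $j$. Hence $t(F,A)\ge\frac12(s+m)^{-h}$, and the lemma follows.
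\end{proof}

For a prime $q$ and $\xi\in(\Z/q\Z)^d$, we call $\theta_\xi(x)=\xi x/q\in\T^d$ a \emph{label map}, and $\T^d$ its \emph{configuration space}. We shall use Chang's theorem \cite{Chang}: if $S\subseteq\Z/q\Z$ has density $\alpha>0$, then there are $\xi_1,\dots,\xi_r$ with $r=O(\log(2/\alpha))$ such that every $\zeta$ with $|\widehat{1_S}(\zeta)|\ge\alpha/2$ is a combination of the $\xi_i$ with coefficients in $\{-1,0,1\}$. For sets of bounded VC-dimension, results like the next one are due to Sisask \cite{Sisask}.

\begin{lemma}[Logarithmic complexity]\label{lem:bohr}
There is $C=C(F)$ such that the following holds. If $0<\nu<1/2$ and $A\subseteq\Z/q\Z$ satisfies $t(F,A)\le\nu^C$, then there are $1\le r\le C\log(1/\nu)$ and $\xi\in(\Z/q\Z)^r$ such that $\|\theta_\xi(x)\|\le1/6r$ implies $x\in\Stab_\nu(A)$.
\end{lemma}

\begin{proof}
Let $\mu=c\nu^2$ for a small constant $c=c(F)$, and let $S=\Stab_\mu(A)$. Then $S=-S$, and $S$ has density $\alpha\ge\mu^{O(1)}$ by Lemma \ref{lem:stab}. Take $\xi$ from Chang's theorem, and take $k=O(\log(1/\mu))$ with $4^{1-k}<\alpha$. The $2k$-fold convolution of $1_S/\alpha$ at $x$ equals
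\[
\sum_\zeta\big(\widehat{1_S}(\zeta)/\alpha\big)^{2k}\cos(2\pi\zeta x/q).
\]
Suppose that $\|\theta_\xi(x)\|\le1/6r$. The terms with $|\widehat{1_S}(\zeta)|\ge\alpha/2$ are non-negative, and the term $\zeta=0$ equals $1$. By Parseval's identity, the other terms contribute at most $4^{1-k}/\alpha<1$ in absolute value. So $x$ is a sum of $2k$ elements of $S$, and $x\in\Stab_{2k\mu}(A)$. Finally $2k\mu\le\nu$ if $c$ is small.
\end{proof}

A sequence of label maps $\theta_{\xi_j}:\Z/q_j\Z\to\T^d$ is \emph{equidistributed} if every non-zero $n\in\Z^d$ satisfies $n\cdot\xi_j\ne0$ for all large $j$. By Weyl's criterion, their images then equidistribute in $\T^d$. For each $d\ge0$, fix a countable dense set $\mathcal{D}_d$ of continuous real functions on $\T^d$.

\begin{definition}[Templates]
A \emph{template} is a tuple $(F,d,\Phi,\eta)$, where $F$ is a bipartite graph, $\Phi\in\mathcal{D}_d$ and $\eta$ is a positive rational. A \emph{witness} for it is a sequence of sets $B_j\subseteq\Z/q_j\Z$, with $q_j\to\infty$ prime, together with equidistributed label maps $\theta_j:\Z/q_j\Z\to\T^d$, such that
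\[
t(F,B_j)\to0\qquad\text{and}\qquad\E_x|1_{B_j}(x)-\Phi(\theta_j(x))|\le\eta\ \text{ for all }j.
\]
\end{definition}

\begin{lemma}[The initial factor]\label{lem:template}
Let $\eta\in(0,1)$ be rational. Let $A_j\subseteq\Z/q_j\Z$, where $q_j\to\infty$ are primes and $t(F,A_j)\to0$. Then a subsequence of $(A_j)$, with suitable label maps, is a witness for some template $(F,d,\Phi,\eta)$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:bohr} with $\nu=\eta/2$ to obtain $\xi_j\in(\Z/q_j\Z)^r$. Passing to a subsequence, we may assume that $r$ is fixed and that, for each $n\in\Z^r$, the equation $n\cdot\xi_j=0$ either holds for all large $j$ or fails for all large $j$. The $n$ of the first kind form a subgroup $L$, and $\Z^r/L$ is torsion-free because the $q_j$ are primes tending to infinity. After a change of basis, $L$ is spanned by the last $r-d$ basis vectors. The first $d$ coordinates then give equidistributed label maps $\theta_j$. Moreover there is $\rho>0$ such that, for all large $j$, $\|\theta_j(x)\|\le\rho$ implies $x\in\Stab_\nu(A_j)$.

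Let $\kappa\ge0$ be a continuous function on $\T^d$ with integral $1$, supported on $\|y\|\le\rho$, and put
\[
\Phi_j(y)=\frac{\E_x1_{A_j}(x)\kappa(y-\theta_j(x))}{\E_x\kappa(\theta_j(x))}.
\]
The function $\Phi_j\circ\theta_j$ is an average of translates of $1_{A_j}$ by elements of $\Stab_\nu(A_j)$, so $\E|1_{A_j}-\Phi_j\circ\theta_j|\le\eta/2$. The denominators tend to $1$, so the $\Phi_j$ are uniformly bounded and equicontinuous. By the Arzel\`a--Ascoli theorem, a subsequence lies within $\eta/2$ of a single $\Phi\in\mathcal{D}_d$ in the uniform norm.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:pull}

We first show that the image of a label map is described, to high accuracy, by its short linear relations. The proof is the nearest plane argument of Babai \cite{Babai}.

\begin{lemma}[Short relations]\label{lem:lattice}
Let $q$ be prime, $\xi\in(\Z/q\Z)^r$ and $P\ge1$. There are $s\ge0$ linearly independent vectors $b_1,\dots,b_s\in\Z^r$, of Euclidean length at most $2^rP$ and with $b_i\cdot\xi=0$, such that the following holds. Every $y\in\T^r$ with $b_i\cdot y=0$ for all $i\leq s$ is within $\sqrt r/P$ of the image of $\theta_\xi$.
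\end{lemma}

\begin{proof}
The lattice $\Lambda=\{n\in\Z^r:n\cdot\xi=0\}$ has dual $\Lambda^*=\Z^r+\Z\xi/q$. By \cite[Proposition 1.6]{LLL}, $\Lambda$ has a basis $b_1,\dots,b_r$ whose Gram--Schmidt vectors satisfy $|b_i|\le2^{r/2}|b_l^*|$ whenever $i\le l$. Let $s$ be the largest index with $|b_s^*|\le P$, or $0$ if there is none. Then $b_1,\dots,b_s$ have the required length.

Lift $y$ to $\mathbb{R}^r$ and consider $z=\sum_{i>s}c_ib_i^*$. For $i\le s$ we have $b_i\cdot z=0$ and $b_i\cdot y\in\Z$. For $i>s$, the number $b_i\cdot z$ is $c_i|b_i^*|^2$ plus a quantity depending only on earlier coefficients. We may therefore choose $c_{s+1},\dots,c_r$ in turn so that $|c_i||b_i^*|^2\le1/2$ and $b_i\cdot(y-z)\in\Z$. Then $y-z\in\Lambda^*$ and $|z|^2\le r/P^2$.
\end{proof}

\begin{proposition}[Pulling back a template]\label{prop:pull}
Suppose that the template $(F,d,\Phi,\eta)$ has a witness. Then there is a set $\calE'$ of primes, with $O((\log X)^2)$ elements up to $X$, such that the following holds. For every prime $p\notin\calE'$ and every label map $\theta:\Z/p\Z\to\T^d$, there are an $F$-free set $A'\subseteq\Z/p\Z$ and $y\in\T^d$ with
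\[
\E_x|1_{A'}(x)-\Phi(y+\theta(x))|\le4\eta.
\]
\end{proposition}

\begin{proof}
Implied constants may depend on the template. It suffices to show that, for large $P$, the conclusion holds for all but $O(\log P)$ primes $p\in[P,2P)$. Fix $P$, and let $B\subseteq\Z/q\Z$ and $\theta_j$ be a term of the witness whose index $j$ is sufficiently large in terms of $P$.

Apply Lemma \ref{lem:bohr} to $B$ with $\nu=P^{-3}$, and append the resulting frequencies to the $d$ frequencies of $\theta_j$. We obtain $\xi\in(\Z/q\Z)^r$ with $r=O(\log P)$, such that the first $d$ coordinates of $\theta_\xi$ are $\theta_j$, and
\begin{equation}\label{eq:stab}
\|\theta_\xi(w)\|\le1/6r\quad\Longrightarrow\quad w\in\Stab_\nu(B).
\end{equation}

\emph{The exceptional primes.} Take $b_1,\dots,b_s$ from Lemma \ref{lem:lattice}, and let $b_i''$ consist of the last $r-d$ coordinates of $b_i$. We claim that the $b_i''$ are linearly independent. Otherwise some integer combination of the $b_i$ is a non-zero relation among the frequencies of $\theta_j$. Given $P$, there are only finitely many possibilities for $(b_1,\dots,b_s)$, so this relation can be taken from a finite list depending only on $P$. For large $j$ this contradicts equidistribution.

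So the matrix with rows $b_i''$ has a non-zero $s\times s$ minor $\Delta$, where $\Delta=1$ if $s=0$. By Hadamard's inequality, $|\Delta|\le(2^rP)^r=\exp(O((\log P)^2))$. Hence $O(\log P)$ primes $p\ge P$ divide $\Delta$. Let $p\in[P,2P)$ be any other prime, and let $\theta=\theta_\zeta$ with $\zeta\in(\Z/p\Z)^d$.

\emph{The pullback.} Since $p\nmid\Delta$, we can extend $\zeta$ to $\tilde\zeta\in(\Z/p\Z)^r$ with $b_i\cdot\tilde\zeta=0$ for all $i\le s$. By Lemma \ref{lem:lattice}, there is a map $\psi:\Z/p\Z\to\Z/q\Z$ with
\begin{equation}\label{eq:psi}
\|\theta_\xi(\psi(x))-\theta_{\tilde\zeta}(x)\|\le\sqrt r/P\le1/60r\qquad\text{for all }x.
\end{equation}
Choose $z\in\Z/q\Z$ uniformly at random, and put $A'=\{x:z+\psi(x)\in B\}$.

Let $W=\{w:\|\theta_\xi(w)\|\le1/60r\}$. The standard lower bound for the size of a Bohr set gives $|W|\ge(60r)^{-r}q$. For $x,x'\in\Z/p\Z$, let $\pi_z(x,x')$ be the proportion of pairs $(w,w')\in W^2$ for which
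\[
1_B\big(z+\psi(x)+w-\psi(x')-w'\big)\ne1_B\big(z+\psi(x-x')\big).
\]
By \eqref{eq:stab} and \eqref{eq:psi}, the two arguments of $1_B$ differ by an element of $\Stab_\nu(B)$ which does not depend on $z$. Thus $\E_z\sum_{x,x'}\pi_z(x,x')\le p^2\nu\le4/P$. Also
\[
\E_z\E_x|1_B(z+\psi(x))-\Phi(\theta_j(z+\psi(x)))|\le\eta.
\]
By Markov's inequality, we may fix $z$ so that every $\pi_z(x,x')$ is at most $12/P$ and the last average over $x$ is at most $3\eta$. Since $\Phi$ is uniformly continuous and $P$ is large, \eqref{eq:psi} gives the required approximation with $y=\theta_j(z)$.

Finally, suppose that $(x_u),(x'_v)$ bi-induce $F$ in $A'$. Choose $w_u,w_v\in W$ independently and uniformly. With probability at least $1-12h^2/P\ge1/2$, the elements $z+\psi(x_u)+w_u$ and $\psi(x_v')+w_v$ bi-induce $F$ in $B$. So $t(F,B)\ge\frac12(60r)^{-rh}$. This is bounded below in terms of $P$ alone, which is impossible for large $j$.
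\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
There are countably many templates. Enumerate those which have a witness, and let $\calE_i$ be the set that Proposition \ref{prop:pull} gives for the $i$th one. Say $|\calE_i\cap[1,X]|\le C_i(\log X)^2$ for $X\geq 2$. Choose $X_i\geq 2$ with $\log X_i\ge2^iC_i$, and put $\calE=\bigcup_i(\calE_i\cap[X_i,\infty))$. Then $|\calE\cap[1,X]|\le(\log X)^3$.

Suppose that the theorem fails for $F$ and $\e$. Then there are primes $p_j\notin\calE$ and sets $A_j\subseteq\Z/p_j\Z$, each $\e$-far from $F$-free, with $t(F,A_j)\to0$. As $t(F,A_j)\ge p_j^{-h}$, we have $p_j\to\infty$. Fix a rational $\eta<\min(1,\e/6)$. By Lemma \ref{lem:template}, we may assume that the $A_j$, with label maps $\theta_j$, witness a template $(F,d,\Phi,\eta)$, say the $i$th one.

For large $j$ we have $p_j\notin\calE_i$, so Proposition \ref{prop:pull} applies to $\theta_j$ and gives $A'$ and $y$. By equidistribution, for large $j$ there is $x_0$ with $\theta_j(x_0)$ so close to $y$ that $\E|1_{A'+x_0}-\Phi\circ\theta_j|\le5\eta$. The set $A'+x_0$ is $F$-free and differs from $A_j$ in at most $6\eta p_j$ elements, a contradiction.
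\end{proof}

\section{A sufficient condition for non-halting}\label{sec:halt}

We turn to Theorem \ref{thm:lower}. It is convenient to work first with several subsets of $\Z$ at once.

\subsection{Systems and patterns}

Fix disjoint finite sets of \emph{left sorts} and \emph{right sorts}. A \emph{system} $g$ consists of a function $g_{ab}:\Z\to\{0,1\}$ for each left sort $a$ and right sort $b$. A \emph{pattern} is a bipartite graph in which each vertex is given a sort from its own side. It \emph{occurs} in $g$ if there are integers $x_u,y_v$ such that $g_{ab}(x_u-y_v)=[uv\text{ is an edge}]$ whenever $u$ has sort $a$ and $v$ has sort $b$.

A \emph{counter machine} has finitely many states, one of them halting, and finitely many counters with values in $\{0,1,2,\dots\}$. The \emph{mode} of a configuration consists of its state and the set of counters equal to $0$. In a non-halting configuration, the mode determines the next state and an increment in $\{-1,0,1\}$ for each counter, and counters equal to $0$ are not decreased. On input $k$, the machine starts in a fixed non-halting state, with $k$ in the first counter and $0$ in the others. We fix a machine for which the set of inputs on which it halts is undecidable \cite[Chapter 14]{Minsky}.

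The \emph{row} of a configuration with mode $\sigma$ and counters $n_1,\dots,n_r$ is the sequence
\[
j\mapsto\big(\sigma,\ [j<1],\ [j<n_1],\dots,[j<n_r]\big)\qquad(j\ge0).
\]
Writing $\sigma$ in binary, we regard its terms as binary vectors of a fixed length. The entries after $\sigma$ are the \emph{threshold bits}. A \emph{run} of length $T\ge1$ is a sequence of $T$ consecutive non-halting configurations. Its \emph{diagram} is the array $D(i,j)$, for $0\le i<T$ and $j\ge0$, formed by their rows.

Let $\ell=5^7$. For $p\in\{3,5\}$, a unit $c$ modulo $p^6$ and $t\ne0$, put
\[
e_p(t)=[v_p(t)\text{ is odd}],\qquad\phi_{p,c}(t)=[p^{-v_p(t)}t\equiv c\bmod p^6],
\]
and let both functions vanish at $0$. Choose $R$ and, for each $p$, an $R\times R$ array $(c_{ab})$ of units modulo $p^6$, so that every subarray with at least $R/p^{6\ell}$ rows and at least $R/p^{6\ell}$ columns contains every unit. For large $R$ a random array has this property, by a union bound over at most $4^R$ subarrays.

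Our sorts are as follows. Each side has sorts $(p,a)$ for $p\in\{3,5\}$ and $0\le a\le R$, and we call $(p,0)$ a \emph{$p$-hub}. There is one left \emph{track sort} $\tau$, and one right track sort $\beta$ for each binary coordinate of a row. There is a left \emph{anchor} for each residue $\rho$ modulo $225$, and a single right anchor. The \emph{$p$-sorts} are the sorts $(p,a)$ and the track sorts. A \emph{$p$-link} is a pair of $p$-sorts from opposite sides, at least one of which is a $p$-hub. Note that the $p$-links form a tree on the $p$-sorts.

\begin{definition}[The system of a run]
The system $f$ of a run with length $T$ and diagram $D$ is given by
\begin{enumerate}
\item $e_p$ on every $p$-link;
\item $\phi_{p,c_{ab}}$ on the pair $((p,a),(p,b))$, for $a,b\ge1$;
\item $f_{\tau\beta}(t)=D(v_3(t),v_5(t))_\beta$ if $v_3(t)<T$, and $f_{\tau\beta}(t)=0$ otherwise;
\item $1_{225\Z}$ between any left sort and the right anchor, and $1_{\rho+225\Z}$ between the left anchor $\rho$ and any other right sort;
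\end{enumerate}
and by $0$ on all remaining pairs.
\end{definition}

Let $M$ be $\ell$ times the number of sorts.

\begin{definition}[Admissible systems]
A pattern is \emph{legal} if it occurs in the system of some run, of length $T$ say, in such a way that no difference $x_u-y_v$ is divisible by $3^T$. A system is \emph{admissible} if every pattern with at most $M$ vertices which occurs in it is legal.
\end{definition}

If $g$ is admissible, then so is the system $t\mapsto g_{ab}(ut+\xi_a-\eta_b)$, for any integers $u,\xi_a,\eta_b$. Also, given intervals $I,I'$ of $\ell$ consecutive integers, there are a run, with system $f$, and integers $x^a_i,y^b_{i'}$ such that
\[
f_{ab}(x^a_i-y^b_{i'})=g_{ab}(i-i')\qquad\text{for all sorts }a,b\text{ and all }i\in I,\ i'\in I',
\]
with none of these differences divisible by $3^T$. We call this a \emph{copy} of $(I,I')$. The $x^a_i$ and $y^b_{i'}$ are its \emph{points}, and $i$ and $i'$ are their \emph{indices}.

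\subsection{Rigidity of valuations}

Fix $p\in\{3,5\}$ and write $v=v_p$. A function $g$ has \emph{center $w$ to depth $d$} on a set $Z\subseteq\Z$, with \emph{parity} $\pi$, if
\[
g(t)\equiv v(t-w)+\pi\pmod2\qquad\text{for all }t\in Z\text{ with }v(t-w)<d.
\]
If $Z$ contains $p^d$ consecutive integers, then
\begin{equation}\label{eq:unique}
\text{two centers to depth $d$ on $Z$, with the same parity, agree modulo }p^{d-1}.
\end{equation}
Indeed, if $v(w-w')=r\le d-2$, then any $t\equiv w+p^{r+1}$ modulo $p^d$ has $v(t-w)=r+1$ and $v(t-w')=r$. A sequence $(z_i)$ is \emph{$d$-isometric} if $\min(v(z_i-z_j),d)=\min(v(i-j),d)$ for all $i,j$.

\begin{lemma}[Gaining one level]\label{lem:rigid}
Let $g$ be admissible, and suppose that on every $p$-link it has center $0$ to depth $2$ on $\Z$, with parity $\pi$.
\begin{enumerate}
\item On every $p$-link, $g$ has some center to depth $3$ on $\Z$, with parity $\pi$.
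\item Suppose that $g$ has center $0$ to depth $4$ on $\Z$ on every $p$-link. Then for every copy there is $\kappa\ge0$ such that $v(x^a_i-y^b_{i'})=\kappa+v(i-i')$ whenever $a,b$ are $p$-sorts and $v(i-i')\le2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a copy of $(I,I')$ and consider only the points of $p$-sorts. These are not all equal, since $g$ is non-constant on links. Let $\kappa$ be the least valuation of a difference of two of them.

\emph{The top level.} For $r\in\{0,1\}$, join $x^a_i$ to $y^b_{i'}$ if $(a,b)$ is a $p$-link and $v(i-i')=r$. On such pairs, $e_p(x^a_i-y^b_{i'})\equiv r+\pi$. Since $p\ge3$ and the links form a tree, the graph for $r=0$ is connected. So one of its edges has valuation exactly $\kappa$, and $\kappa\equiv\pi$ modulo $2$. Every edge of the graph for $r=1$ therefore has valuation greater than $\kappa$. That graph connects any two points whose indices are congruent modulo $p$.

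Subtract one of the points from all of them and divide by $p^\kappa$. The values of the functions $\phi_{p,c}$ are unchanged, and on links we now have $g_{ab}(i-i')\equiv v(x^a_i-y^b_{i'})+\pi$ whenever the two points differ. Moreover, a point with index $i$ is congruent to $\gamma(i)$ modulo $p$, for some non-constant $\gamma:\Z/p\Z\to\Z/p\Z$.

\emph{An arithmetic progression.} By the pigeonhole principle, at least $R/p^{6\ell}$ of the left sorts $(p,a)$ with $a\ge1$ have the same reduction $X(i)$ of $x^a_i$ modulo $p^6$. Likewise, at least $R/p^{6\ell}$ of the right sorts $(p,b)$ with $b\geq1$ have the same reduction $Y(i')$. Every $\phi_{p,c}$ appears between these two sets of sorts. It follows that
\begin{equation}\label{eq:inv}
i-i'=j-j'\quad\Longrightarrow\quad X(i)-Y(i')=X(j)-Y(j'),\quad\text{if both sides are units.}
\end{equation}
To see this, take $a,b$ from the two sets with $c_{ab}=X(i)-Y(i')$, and use $g_{ab}(j-j')=g_{ab}(i-i')=1$.

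Apply \eqref{eq:inv} to $p$ consecutive pairs $(i+n,i'+n)$ with $i-i'\equiv1$ modulo $p$. We find that the non-zero numbers among the $p$ differences $\gamma(z+1)-\gamma(z)$ are all equal. These differences sum to $0$ in $\Z/p\Z$ and are not all zero, so they are all non-zero and equal. Thus $\gamma$ is a bijection, and $X(i)-Y(i')$ is a unit whenever $p\nmid i-i'$.

Given $i,i+1,i+2\in I$, choose $i',i'+1\in I'$ with $i'\not\equiv i,i+1$ modulo $p$. Two applications of \eqref{eq:inv} give $X(i+2)-X(i+1)=X(i+1)-X(i)$. So $X$ is an arithmetic progression whose common difference is a unit. In particular, $x^a$ is $6$-isometric for some left sort $(p,a)$.

\emph{Passing along links.} Suppose that $(a,b)$ is a $p$-link and $x^a$ is $d$-isometric, with $d\le6$. Then $x^a$ meets every class modulo $p^d$, so for each $i'\in I'$ there is $w(i')\in I$ with $y^b_{i'}\equiv x^a_{w(i')}$ modulo $p^d$. Consequently
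\begin{equation}\label{eq:locate}
g_{ab}\text{ has center }w(i')-i'\text{ to depth }d\text{ on }I-i',\text{ with parity }\pi.
\end{equation}
Comparing consecutive $i'$ using \eqref{eq:unique}, we see that $w(i')-i'$ is constant modulo $p^{d-1}$. Hence $y^b$ is $(d-1)$-isometric. The same holds with the sides exchanged: if $y^b$ is $d$-isometric and $x^a_i\equiv y^b_{w(i)}$ modulo $p^d$, then $g_{ab}$ has center $i-w(i)$ to depth $d$ on $i-I'$, and $x^a$ is $(d-1)$-isometric. It follows that the right hub is $5$-isometric and the left hub is $4$-isometric.

Every link contains a hub, and $I,I'$ are arbitrary. So by \eqref{eq:locate} and its mirror image, $g_{ab}$ has a center to depth $4$ on every interval of length $\ell$. The centers on consecutive intervals agree modulo $p^3$ by \eqref{eq:unique}. This proves (i).

For (ii), take $d=4$ in \eqref{eq:locate} and its mirror image, and compare with the center $0$. By \eqref{eq:unique}, every point is congruent modulo $p^3$ to a point of the opposite hub, with an index congruent to its own modulo $p^3$. This applies to the right hub too, so every point is congruent in this way to a point of the left hub. Since the left hub is $4$-isometric, (ii) follows on undoing the division by $p^\kappa$.
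\end{proof}

\begin{lemma}[$p$-adic centers]\label{lem:centers}
Under the hypotheses of Lemma \ref{lem:rigid}, each $p$-link $(a,b)$ has a $p$-adic integer $w_{ab}$ such that $g_{ab}(t)\equiv v(t-w_{ab})+\pi$ for all integers $t\ne w_{ab}$.
\end{lemma}

\begin{proof}
Suppose that every link has an integer center $w_{ab}$ to depth $d\ge2$ on $\Z$. As the links form a tree, we can write $w_{ab}=\xi_a-\eta_b$. The system $g_{ab}(p^{d-2}t+\xi_a-\eta_b)$ is admissible and has center $0$ to depth $2$, with parity $\pi+d$. By Lemma \ref{lem:rigid}(i), it has centers $w'_{ab}$ to depth $3$. Then $w_{ab}+p^{d-2}w'_{ab}$ is a center for $g_{ab}$ to depth $d+1$. The successive centers converge $p$-adically, and their limit is as required.
\end{proof}

\subsection{Reading the computation}

\begin{proposition}[Sufficient condition for non-halting]\label{prop:halt}
Let $k\ge0$, and let $g$ be an admissible system with the following properties.
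\begin{enumerate}
\item For $p\in\{3,5\}$, on every $p$-link $g$ has center $0$, with parity $0$, to depth $2$ on $\Z$ and to depth $k+4$ on $[0,15^{k+4})$.
\item For $0\le j\le k+1$, the vector $(g_{\tau\beta}(5^j))_\beta$ is the $j$th term of the row of the initial configuration on input $k$.
\end{enumerate}
Then the machine does not halt on input $k$.
\end{proposition}

\begin{proof}
For each $p$, write the centers from Lemma \ref{lem:centers} as $w_{ab}=\xi^p_a-\eta^p_b$, where $\xi^p_a,\eta^p_b$ are $p$-adic integers and $\eta^p_b=0$ for the right $p$-hub. By (i) and \eqref{eq:unique}, all of these numbers are divisible by $p^{k+3}$. The \emph{$\beta$-coordinates} of an integer $z$ are
\[
\big(v_3(z-\xi^3_\tau+\eta^3_\beta),\ v_5(z-\xi^5_\tau+\eta^5_\beta)\big).
\]

Fix $i,j\ge0$. By the Chinese remainder theorem, there are integers $\xi_a,\eta_b$ which are congruent to $\xi^p_a,\eta^p_b$ modulo $p^{i+j+4}$ for each $p$ and all $p$-sorts. The system
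\[
g'_{ab}(t)=g_{ab}(3^i5^jt+\xi_a-\eta_b)
\]
satisfies the hypothesis of Lemma \ref{lem:rigid}(ii) for both primes. Apply that lemma to a copy of $(I,[0,\ell))$, where $I$ is any interval of length $\ell$. We obtain a run, with diagram $D$, and $\kappa_3,\kappa_5\geq 0$ such that
\begin{equation}\label{eq:block}
g'_{\tau\beta}(t)=D(\kappa_3+v_3(t),\kappa_5+v_5(t))_\beta\qquad\text{for }t\in I\text{ with }v_3(t)\le1,\ v_5(t)\le2.
\end{equation}
Both rows $\kappa_3$ and $\kappa_3+1$ belong to the run, since no difference in the copy is divisible by $3^T$.

Comparing overlapping intervals $I$, we see that $g'_{\tau\beta}$ is constant on the integers coprime to $15$. In other words, $g_{\tau\beta}$ is constant on the integers with $\beta$-coordinates $(i,j)$. Call this value $D'(i,j)_\beta$. By \eqref{eq:block}, every block of $D'$ formed by two consecutive rows and three consecutive columns is a block of the diagram of some run. In particular, along each row of $D'$ the mode is constant and the threshold bits are non-increasing.

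We show by induction that row $i$ of $D'$ is the row of the $i$th configuration on input $k$. For $j\le k+1$, the integer $5^j$ has $\beta$-coordinates $(0,j)$, so $D'(0,j)$ is correct by (ii). All threshold bits vanish at $j=k+1$, so the rest of row $0$ is correct too.

Suppose that row $i$ is correct. Each block on rows $i$ and $i+1$ comes from a step of some run which starts in the same mode. That step has the same next state and the same increments as the true one. So the state in row $i+1$ is correct, and the threshold bits in the middle column of the block are correct, being determined by the increments and the upper row. For the block on columns $0,1,2$, the bit $[j<1]$ shows that it occupies columns $0,1,2$ of that run as well. Hence the threshold bits in column $0$, and the set of counters equal to $0$, are also correct. This completes the induction.

Every state appearing in $D'$ appears in a run, and so is non-halting.
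\end{proof}

\section{From systems to sets}\label{sec:single}

We now encode the system of a run as a single subset of $\Z/N\Z$, and all the illegal patterns as a single graph $F$. This is possible because the systems have uniformly bounded VC-dimension.

\begin{lemma}[Bounded VC-dimension]\label{lem:vc}
There is $d\ge3$ such that, for the system $f$ of any run, no set of $d$ integers is shattered by the family of all functions $1_J(t)$ and $1_J(t)f_{ab}(\pm(t-y))$. Here $J$ ranges over intervals, $y$ over $\Z$, and $a,b$ over sorts.
\end{lemma}

\begin{proof}
It suffices to show that the translates of each $f_{ab}$ have polynomially many traces on a finite set $S$, uniformly over runs. This is clear for the anchors. Given $y$, let $s_p\in S$ maximize $r_p=v_p(s_p-y)$. Then $v_p(s-y)=\min(r_p,v_p(s-s_p))$ for all $s\in S$. There are $|S|$ choices for each $s_p$, so regard them as fixed.

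The trace of $e_p$ is determined by the parity of $r_p$ and its position among the numbers $v_p(s-s_p)$. The trace of $\phi_{p,c}$ is determined by $p^{-r_p}(s_p-y)$ modulo $p^6$ and the position of $r_p$ among the numbers $v_p(s-s_p)+n$ with $|n|\le6$. (If $r_p=\infty$, then $y=s_p$.) Finally, each $f_{\tau\beta}$ has the form $[v_5(t)<n(v_3(t))]$ for some function $n$ with values in $\{0,1,\dots,\infty\}$. Its trace is determined by the position of $r_3$ among the $v_3(s-s_3)$, and by the relative order of $r_5$, $n(r_3)$ and the fixed numbers $v_5(s-s_5)$ and $n(v_3(s-s_3))$.
\end{proof}

\subsection{The graph $F$}

Let $P_1,\dots,P_s$ be the illegal patterns with at most $M$ vertices in which no two vertices have the same sort and the same neighborhood. Deleting one of two such vertices does not affect legality, so a system is admissible if no $P_i$ occurs in it. We have $s\ge1$, since otherwise Proposition \ref{prop:halt} would show that the machine never halts.

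Let $n$ be large in terms of everything so far; $o(1)$ will refer to $n\to\infty$. Take $2n$ \emph{markers} on each side, split into a first and a second part of size $n$. Join markers on opposite sides independently at random, with probability $1/4$ between the two first parts and $1/2$ otherwise. By Chernoff's inequality and the union bound, we may fix an outcome with the following properties.
\begin{enumerate}[label=\normalfont(M\arabic*)]
\item For any set of at most $d$ markers on one side and any subset of it, at least $2^{-d-1}n$ markers are adjacent to that subset and to no other member of the set.
\item There is an edge between any two sets of at least $\sqrt n$ markers on opposite sides.
\item Each marker has $(1/2+o(1))n$ neighbors in each opposite part, except that a marker in a first part has $(1/4+o(1))n$ neighbors in the opposite first part.
\end{enumerate}

Fix distinct numbers $a_{i,\sigma}\in(0.7,0.8)$, independent of $n$, one for each $i\le s$ and each sort $\sigma$ used in $P_i$. The graph $F$ is the disjoint union of the marker graph and $P_1,\dots,P_s$, with the following edges added. Each vertex of $P_i$ of sort $\sigma$ is joined to the first $\lfloor a_{i,\sigma}n\rfloor$ markers of the opposite first part, and to the first $\lfloor(3/2-a_{i,\sigma})n\rfloor$ markers of the opposite second part.

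No two vertices of $F$ have the same neighborhood, so every assignment bi-inducing $F$ is injective on each side. By (M2), any two vertices on opposite sides are joined by a walk of length $3$ through two markers, even if $o(n)$ markers are excluded.

\subsection{A $3$-coloring and its pullback}

A \emph{label} is either a sort, or a pair $(w,j)$ with $j\le s$ and $w$ a vertex of $F$ outside $P_j$. For each $j$, let $\lambda_j$ send each vertex of $P_j$ to its sort and every other vertex $w$ to $(w,j)$. Give a pair $(u,v)$ consisting of a left label and a right label
\begin{itemize}
\item color $2$ if both are sorts;
\item color $1$ if they are not both sorts, and $(u,v)$ is the image of an edge of $F$ under some $\lambda_j$;
\item color $0$ otherwise.
\end{itemize}
If $w,w'$ are on opposite sides and not both in $P_j$, then the color of $(\lambda_j(w),\lambda_j(w'))$ is $[ww'\text{ is an edge}]$.

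As in the Sidon set construction of Babai and S\'os \cite{BS}, we place this coloring in a cyclic group. Assign distinct powers $\alpha_u$ of $10$ to the labels, and let $m=10\max_u\alpha_u$. Then
\begin{equation}\label{eq:diss}
\sum_uc_u\alpha_u\equiv0\pmod m\quad\text{and}\quad\sum_u|c_u|\le8\quad\text{imply that every integer }c_u\text{ is }0.
\end{equation}

Given a run with system $f$, and a large integer $N$, put $W=N/100$. Let $\tilde A\subseteq\Z$ consist of the integers $z=\alpha_u-\alpha_v+mt$ such that either
\begin{itemize}
\item $(u,v)$ has color $1$ and $|z|\le W$, or
\item $(u,v)$ has color $2$, $f_{uv}(t)=1$ and $|z|\le3W$.
\end{itemize}
Let $A$ be the image of $\tilde A$ in $\Z/N\Z$.

\begin{proposition}[Copies of $F$ are rare]\label{prop:rare}
There is a constant $C$ such that, for every run of length $T$ and all sufficiently large $N$, we have $t(F,A)\le C3^{-T}$.
\end{proposition}

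\begin{proof}
Take an assignment bi-inducing $F$ in $A$. Since $F$ has diameter at most $4$, it lifts to an assignment of integers with differences at most $24W$, which bi-induces $F$ in $\tilde A$. We identify vertices with these integers.

\emph{Every vertex has a label.} By (M1) and Lemma \ref{lem:vc}, fewer than $d$ markers on either side lie in any one class modulo $m$. Take right markers $y\not\equiv y'$ modulo $m$, and let $X$ be the set of markers adjacent to both. For $x\in X$ we have $x-y\equiv\alpha_u-\alpha_v$ and $x-y'\equiv\alpha_{u'}-\alpha_{v'}$ for some labels, so
\[
y'-y\equiv(\alpha_u-\alpha_{u'})-(\alpha_v-\alpha_{v'}).
\]
By \eqref{eq:diss}, the right-hand side is the same non-zero formal expression for every $x\in X$. If both brackets were non-zero, it would determine $(u,v)$, and all of $X$ would lie in one class modulo $m$. So exactly one bracket vanishes. If it is the first, then $v$ is fixed, and after a translation every $x\in X$ is congruent to $\alpha_u$ for some left label $u$. If it is the second, we negate all the integers and exchange the two sides of $F$. After a translation, every element of $X$ is then congruent to $\alpha_v$ for some right label $v$. The rest of the argument applies to both cases.

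Say that a vertex \emph{has label $u$} if it is congruent to $\alpha_u$ and $u$ is on the same side as the vertex. By \eqref{eq:diss}, a vertex adjacent to two vertices with different labels has a label itself. This applies to every vertex adjacent to $d$ labelled markers. By (M1), all markers opposite to $X$ therefore have labels, and hence so do all vertices of $F$.

\emph{Most markers keep their role.} Call $(w,j)$ a \emph{marker label of index $j$} if $w$ is a marker. The number of other labels is independent of $n$, so $O(1)$ markers have such labels. Discard these. Then discard, on each side, the $\lceil\sqrt n\rceil$ largest and the $\lceil\sqrt n\rceil$ smallest of the remaining markers. Call the surviving markers \emph{ordinary}.

By (M2), there is an edge between the largest left and the smallest right markers just discarded, and likewise with the sides exchanged. Hence $|x-y|\le W$ for all ordinary $x,y$ on opposite sides. So two ordinary markers are adjacent precisely when their labels have color $1$.

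By (M1), any two markers on the same side have a common ordinary neighbor, and some ordinary marker is adjacent to just one of them. It follows that the ordinary markers have distinct labels, all of one index $j$. They thus use all but $o(n)$ of the marker labels of index $j$. By (M3), degrees distinguish the first part from the second, so each ordinary marker has a label from its own part.

\emph{The pattern $P_j$ occurs.} Let $w$ be a vertex of $P_j$ of sort $\sigma$, and write $a=a_{j,\sigma}$. The label of $w$ has color $1$ with at least $(a-o(1))n$ marker labels of index $j$ from a first part, and with at least $(3/2-a-o(1))n$ from a second part. By (M3) and the choice of the numbers $a_{i,\sigma}$, the only such label is $\sigma$. In particular, the sides were not exchanged.

So the vertices of $P_j$ have the form $\alpha_\sigma+mx'$ on the left and $\alpha_{\sigma'}+my'$ on the right. Any two of them on opposite sides are joined by a walk of length $3$ through ordinary markers, so they differ by at most $3W$. Hence $P_j$ occurs in $f$ at the integers $x',y'$. Since $P_j$ is illegal, some $x'-y'$ is divisible by $3^T$.

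Thus one of the differences in the original assignment lies in the image of
\[
\{\alpha_\sigma-\alpha_{\sigma'}+mt:\ \sigma,\sigma'\text{ sorts},\ 3^T\mid t\}\cap[-3W,3W].
\]
This set has $O(3^{-T}N)$ elements for large $N$, and a union bound finishes the proof.
\end{proof}

\section{A lower bound}\label{sec:lower}

Suppose that the machine halts on input $k$, after $T(k)$ steps. Let $f$ be the system of the run formed by its first $T(k)$ configurations, and let $A\subseteq\Z/N\Z$ be the associated set.

\begin{proposition}[Halting runs cannot be repaired]\label{prop:far}
There is a rational $c>0$, independent of $k$, such that $A$ is $c15^{-k}$-far from $F$-free for all sufficiently large $N$.
\end{proposition}

\begin{proof}
Let $\e=c15^{-k}$ with $c$ small. Suppose that for infinitely many $N$ there is an $F$-free set $A'$ with $|A\Delta A'|\le\e N$. Put $H=\lfloor W/20m\rfloor$. For a left label $u$ and a right label $v$, define
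\[
g_{uv}(t)=1_{A'}(\alpha_u-\alpha_v+mt).
\]
On $[-10H,10H]$, the corresponding function for $A$ is $f_{uv}$ if $(u,v)$ has color $2$, and is constant and equal to the color otherwise. Call $t$ an \emph{error} for $(u,v)$ if $g_{uv}(t)$ differs from this function. Each pair has at most $\e N=O(\e H)$ errors in $[-10H,10H]$. The pairs of sorts form a system $g$, about which we make three claims.

First, no $P_j$ occurs in $g$ at integers in $[-3H,3H]$. Otherwise, let $z_w$ be these integers for the vertices $w$ of $P_j$, and choose $z_w\in[0,H]$ independently and uniformly for the other vertices of $F$. Each pair of vertices not both in $P_j$ gives an error with probability $O(\e)$. So for some choice there are no such errors, and the elements $\alpha_{\lambda_j(w)}+mz_w$ bi-induce $F$ in $A'$, a contradiction.

Second, on every $p$-link $(a,b)$, $g$ has center $0$ to depth $2$ on $[-2H,2H]$, with parity $0$. Let $t$ be in this range, with $v_p(t)\le1$. Consider a left vertex of sort $a$ at $t$ and a right vertex of sort $b$ at $0$. Add a left anchor of residue $t$ at $x^*$ and a right anchor at $y^*$, chosen independently and uniformly from $t+225\{0,\dots,\lfloor H/225\rfloor\}$. Each of the three pairs involving an anchor is an edge with probability $1-O(\e)$, so we may assume that all three are. By the first claim, this four-vertex pattern is legal. In any occurrence in the system of a run, the three edges force the difference of the two original vertices to be $t$ modulo $225$. Hence $g_{ab}(t)=e_p(t)$.

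Third, let $\Pi=15^{k+4}$. There are at least $H/\Pi$ disjoint intervals $[t_0,t_0+\Pi)$ with $t_0\in[0,H]$ divisible by $\Pi$. If $c$ is small enough, one of them contains no error for any pair of sorts.

Now pass to a subsequence of values of $N$ along which the systems $t\mapsto g_{ab}(t_0+t)$ converge pointwise on $\Z$. The limit is admissible by the first claim. It satisfies (i) and (ii) of Proposition \ref{prop:halt} by the second and third claims. So the machine does not halt on input $k$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Let $\delta$ be computable, let $C$ and $c$ be as in Propositions \ref{prop:rare} and \ref{prop:far}, and put $K(k)=\lceil15^k/c\rceil$. If $C3^{-T(k)}\ge\delta(K(k))$ held for every input $k$ on which the machine halts, then $T(k)$ would be bounded by a computable function, and halting would be decidable. So there is a halting input $k$ with $C3^{-T(k)}<\delta(K)$, where $K=K(k)$. For all large $N$, the set $A\subseteq\Z/N\Z$ is then $(1/K)$-far from $F$-free and satisfies $t(F,A)<\delta(K)$.

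A finite abelian group of exponent $N$ has the form $\Z/N\Z\times G'$, and $t(F,A\times G')=t(F,A)$. Suppose that an $F$-free set were within distance $N|G'|/K$ of $A\times G'$. By averaging, one of its slices over an element of $G'$ would be an $F$-free subset of $\Z/N\Z$ within distance $N/K$ of $A$. Hence $A\times G'$ is also $(1/K)$-far from $F$-free.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dich}]
Theorem \ref{thm:afz} shows that (i) implies (ii), and (ii) clearly implies (iii). If (i) fails, then (iii) fails for the graph of Theorem \ref{thm:lower}.
\end{proof}

\end{document}
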